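\documentclass[a4paper,oneside]{scrartcl}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\nvol}{\widehat{\mathrm{vol}}}
\newcommand{\Ysup}{\mathcal Y^{\T}_{\sup}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\sH}{\mathsf H}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ba}{{\bar\alpha}}
\newcommand{\bb}{{\bar\beta}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title{The CR Yamabe invariant of a Fano manifold and the normalised volume}
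\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract.} We compute the CR Yamabe invariant of every Fano manifold of dimension $n$. Up to a dimensional constant, it is the $(n+1)$-st root of the normalised volume of the anticanonical cone. No stability assumption is needed, so this gives a differential-geometric meaning to the normalised volume even for cones that carry no Ricci-flat K\"ahler cone metric. It follows that the invariant reaches the bound given by the Reeb cone exactly when the cone is K-semistable, and that the maximisers of the CR Yamabe energy are exactly the Sasaki-Einstein structures. The proof produces almost Einstein pseudo-hermitian structures over any Fano manifold, by means of a parabolic flow, and shows that they almost solve the CR Yamabe problem.
\end{abstract}

\tableofcontents

\section{Introduction}

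The subject of this paper is the \emph{CR Yamabe invariant} of a polarised manifold $(X,L)$, which Lahdili, Legendre and Scarpa introduced in \cite{LLS} to study Sasaki structures of constant scalar curvature. It is a max-min value of the total Tanaka-Webster scalar curvature on the circle bundle of $L$. They bound it from above by a number read off from the Sasaki-Reeb cone, and prove that equality forces K-semistability.

Their results in the opposite direction require non-positive curvature, where each conformal class contains a single solution of the CR Yamabe problem. In positive curvature this uniqueness is lost, and lower bounds amount to sharp Sobolev inequalities.

Here we determine the invariant for all Fano manifolds. The answer is Li's \emph{normalised volume} \cite{Li18}, the central invariant in the stability theory of klt singularities. In general it is not visible in the Reeb cone of $(X,L)$, but only in that of a singular degeneration. The statements are as follows.

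\subsection{The CR Yamabe invariant and the normalised volume}

Let $n=\dim X$, let $N$ be the circle bundle of $L^\vee$, and fix a compact torus $\T$ of automorphisms of $(X,L)$ containing the fibrewise $U(1)$. A $\T$-invariant K\"ahler form $\omega$ in the class of $L$ determines a contact form $\eta_\omega$ on $N$, and we write $[\eta_\omega]^\T$ for the set of its $\T$-invariant positive multiples. Following \cite{LLS}, set
\[
\mathrm{EH}(\alpha)=\frac{\int_N\mathrm{Scal}^{\mathrm{TW}}(\alpha)\,\alpha\wedge d\alpha^n/n!}{\big(\int_N\alpha\wedge d\alpha^n/n!\big)^{n/(n+1)}},\qquad
\mathcal Y^\T_{CR}(\omega)=\inf_{[\eta_\omega]^\T}\mathrm{EH},\qquad
\Ysup(X,L)=\sup_\omega\mathcal Y^\T_{CR}(\omega).
\]

Suppose that $c_1(X)$ is a positive multiple of $c_1(L)$. The cone $Z=\operatorname{Spec}\bigoplus_kH^0(X,L^k)$ then has a klt singularity at its vertex $o$, whose normalised volume is
\[
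\nvol(Z,o)=\inf_vA_Z(v)^{n+1}\operatorname{vol}(v).
\]
Here $v$ ranges over the valuations centred at $o$, and $A_Z$ is the log discrepancy.

\begin{theorem}\label{thm:main}
Let $X$ be a Fano manifold of dimension $n$, polarised by a rational multiple $L$ of $-K_X$. For every torus $\T$ as above,
\[
\Ysup(X,L)=4\pi n\left(\frac{\nvol(Z,o)}{n!}\right)^{\frac1{n+1}}.
\]
\end{theorem}

Equivalently, the ratio of $\Ysup(X,L)$ to the Yamabe constant of the standard CR sphere is the $(n+1)$-st root of $\nvol(Z,o)/\nvol(\mathbb C^{n+1},0)$. In particular the invariant does not depend on $\T$. It also inherits the known properties of $\nvol$: it is Zariski lower semicontinuous in families \cite{BL}, and it takes finitely many values in an algebraic family \cite{Xu}.

Two special cases follow from earlier work. If $N$ is Sasaki-Einstein, the lower bound comes from the Obata theorem of Jerison and Lee \cite{JL}, in the form given by Wang \cite{Wa}. If $X$ is K-semistable, it comes from Li's metrics with $\mathrm{Ric}\ge(1-\varepsilon)\omega$ \cite{Li17b} and the Sobolev inequality under a Ricci lower bound. Neither argument applies when the valuation computing $\nvol(Z,o)$ is not induced by a vector field on $Z$.

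The closest precedent for Theorem~\ref{thm:main} is the algebraic formula of Dervan and Sz\'ekelyhidi \cite{DS} for the supremum of Perelman's entropy on a Fano manifold. Their proof relies on the monotonicity of the entropy along the K\"ahler-Ricci flow. We know of no counterpart of this for the CR Yamabe energy, and we proceed differently.

\subsection{K-semistability and Sasaki-Einstein structures}

Let $\mathcal{EH}_{\min}$ be the minimum of $\mathrm{EH}$ over the Sasaki forms whose Reeb field lies in $\operatorname{Lie}\T$, and let $\chi_{\min}$ be a minimising Reeb field. By \cite[Theorem 1.4]{LLS}, the equality $\Ysup=\mathcal{EH}_{\min}$ implies K-semistability. The converse is conjectured there in non-positive curvature, in the case when $\chi_{\min}$ is the fibrewise vector field. We obtain it for Fano manifolds and every $\chi_{\min}$.

\begin{corollary}\label{cor:main}
With the hypotheses of Theorem~\ref{thm:main}:
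\begin{enumerate}
\item $\Ysup(X,L)=\mathcal{EH}_{\min}$ if and only if the Fano cone $(Z,\chi_{\min})$ is K-semistable;
\item $\omega$ maximises $\mathcal Y^\T_{CR}$ if and only if $[\eta_\omega]^\T$ contains a Sasaki-Einstein form.
\end{enumerate}
\end{corollary}

\subsection{Almost Einstein structures on unstable manifolds}

Take $L=-K_X$. The Ricci potential of $\omega$ singles out a \emph{pseudo-Einstein} form $\theta_\omega\in[\eta_\omega]^\T$, unique up to scale. Its total volume $\cA$ is Fefferman's hypersurface measure of the unit circle bundle in $K_X$. We compare it with the volume $\cV$ of the enclosed disc bundle through the isoperimetric quotient $\cF=\cA^{n+2}/\cV^{n+1}$. This quotient was considered for domains in $\mathbb C^n$ by Barrett \cite{Ba}. Here it plays the role of He's $H$-functional \cite{He}.

\begin{theorem}\label{thm:almost}
For every Fano manifold, $\sup_\omega\cF(\omega)=\nvol(Z,o)$. Moreover, there is a $\T$-invariant maximising sequence $\omega_j$ with the following properties. The forms $\theta_{\omega_j}$, scaled to unit volume, have uniformly bounded Webster scalar curvature. This curvature tends to a positive constant in $L^2$, and their torsion tends to zero in $L^2$.
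\end{theorem}

Thus the Einstein equation can always be solved approximately, whatever the stability of $X$. Theorem~\ref{thm:main} follows by combining this with a stable form of the Jerison-Lee theorem, Theorem~\ref{thm:obata}.

\paragraph{Plan of the paper and some remarks.}
Section~\ref{sec:prelim} fixes notation, recalls the algebraic results we need, and proves the upper bound in Theorem~\ref{thm:main}. In Section~\ref{sec:degen} we construct a maximising sequence for $\cF$ from the K-polystable degeneration of $Z$. In Section~\ref{sec:flow} we regularise it by a flow that increases $\cF$, and prove Theorem~\ref{thm:almost}. Section~\ref{sec:obata} contains the lower bound for the Yamabe energy and completes the proofs.

\begin{remark}
As in \cite{LLS}, all conformal factors are invariant under the fibrewise circle, and our estimates use that the Yamabe equation is then subcritical on $X$. We do not prove the analogue of Theorem~\ref{thm:main} for arbitrary conformal factors on $N$.
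\end{remark}

\section{The CR Yamabe invariant and the Sasaki-Einstein problem}\label{sec:prelim}

Both $L$ and $-K_X$ are powers of a common line bundle. Replacing $L$ by $L^d$ divides $(\Ysup)^{n+1}$ by $d$, because $N$ is replaced by $N/\mathbb Z_d$. It also divides $\nvol(Z,o)$ by $d$, by the finite degree formula \cite{XZ21}. From now on we therefore take $L=-K_X$, and abbreviate
\[
\nvol=\nvol(Z,o),\qquad m=n+2,\qquad q=2+2/n.
\]

\subsection{The pseudo-Einstein form of a K\"ahler metric}

Let $\phi$ be a smooth positively curved metric on $-K_X$, written additively, so that $e^{-\phi}$ is a volume form on $X$. We put
\[
\omega=\ddb\phi,\qquad dV=(\omega/2\pi)^n,\qquad \square u=g^{i\bar j}u_{i\bar j},\qquad |du|^2=g^{i\bar j}u_iu_{\bar j},\qquad R=g^{i\bar j}R_{i\bar j}.
\]
The formulas of \cite[\S2]{LLS} give $\mathcal Y^\T_{CR}(\omega)=4\pi(n!)^{-1/(n+1)}\,Y^\T(\omega)$, where
\begin{equation}\label{eq:Y}
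Y^\T(\omega)=\inf_u\frac{\int_X(Ru^2+2q|du|^2)\,dV}{\|u\|^2_{L^q(dV)}}
\end{equation}
and $u$ ranges over the positive $\T$-invariant functions on $X$. We write $Y(\omega)$ for the infimum over all positive functions, so that $Y\le Y^\T$. It is attained by a smooth positive function \cite[Proposition 2.3]{LLS}. Theorem~\ref{thm:main} states that $\sup Y^\T=n\,\nvol{}^{1/(n+1)}$.

For pseudo-hermitian geometry we use the conventions of Lee \cite{Lee}. The form $\eta=\eta_\omega$, with $d\eta=\omega$, has no torsion, and its Webster scalar curvature is $R=\frac12\mathrm{Scal}^{\mathrm{TW}}(\eta)$. If $\hat\theta=e^w\theta$, then in a unitary frame for $\theta$
\begin{equation}\label{eq:conf}
\begin{split}
\hat A_{\alpha\beta}&=A_{\alpha\beta}+i(w_{\alpha\beta}-w_\alpha w_\beta),\\
\hat R_{\alpha\bb}&=R_{\alpha\bb}-\tfrac m2(w_{\alpha\bb}+w_{\bb\alpha})-\big(\re w_{\gamma\bar\gamma}+(n+1)|\partial w|^2\big)\delta_{\alpha\beta}.
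\end{split}
\end{equation}

Define a positive function $f=f_\phi$ by
\begin{equation}\label{eq:f}
dV=f^me^{-\phi},\qquad\text{so that}\qquad R_{i\bar j}=g_{i\bar j}-m(\log f)_{i\bar j},
\end{equation}
and let $\theta_\phi=f^{-1}\eta$. Up to scale it depends only on $\omega$, and it is the form $\theta_\omega$ of the Introduction. By \eqref{eq:conf}, its torsion is $-if_{ij}/f$, and its Webster Ricci tensor is $r$ times its Levi form, where
\begin{equation}\label{eq:r}
r=f+\square f-m|df|^2/f.
\end{equation}
Write $d\nu=e^{-\phi}$, and set
\[
\cV=\int_Xd\nu,\qquad \cA=\int_Xf\,d\nu=\int_Xf^{-n-1}dV,\qquad \bar f=\frac{\cA}{\cV},\qquad \cF=\frac{\cA^{m}}{\cV^{n+1}}.
\]
The quotient $\cF$ depends only on $\omega$.

The operator $\square_fu=\square u-m\,u_i(\log f)_{\bar i}$ is self-adjoint on complex functions in $L^2(\nu)$. Differentiating it and using \eqref{eq:f} gives Futaki's Bochner formula \cite{Fu}
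\begin{equation}\label{eq:bochner}
\int|u_{ij}|^2d\nu=\int|\square_fu|^2d\nu-\int|u_i|^2d\nu.
\end{equation}
Hence $P=-\square_f-1$ is non-negative on functions of $\nu$-mean zero. Note that $P(f-\bar f)=\bar f-r$. The \emph{deficit} of $\phi$ is
\[
\cD=\big\langle P(f-\bar f),f-\bar f\big\rangle_{L^2(\nu)}=\int\big(|df|^2-(f-\bar f)^2\big)d\nu\ \ge0.
\]

\begin{lemma}\label{lem:deficit}
If $\omega$ is $\T$-invariant, then $Y^\T(\omega)\le n\cF^{1/(n+1)}-n\cD\cA^{-n/(n+1)}$. Moreover,
\begin{equation}\label{eq:interp}
\|r-\bar f\|_{L^2(\nu)}^2\le\cD^{1/2}\|dr\|_{L^2(\nu)},\qquad \|f_{ij}\|^2_{L^2(\nu)}=\|r-\bar f\|^2_{L^2(\nu)}+\cD.
\end{equation}
\end{lemma}

\begin{proof}
Take $u=f^{-n/2}$ in \eqref{eq:Y}. The denominator is $\cA^{n/(n+1)}$. Since $R=n-m\square\log f$, the numerator is
\[
n\int(f^2-|df|^2)\,d\nu=n(\cA^2/\cV-\cD).
\]
The first relation in \eqref{eq:interp} is the Cauchy-Schwarz inequality for the form $\langle P\cdot,\cdot\rangle$, applied to $f-\bar f$ and $\bar f-r$. The second is \eqref{eq:bochner}, whose right-hand side equals $\langle(P^2+P)u,u\rangle$, for $u=f-\bar f$.
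\end{proof}

\subsection{The normalised volume and the stable degeneration}

A prime divisor $E$ over $X$ and real numbers $a>0$, $b\ge0$ define a valuation $v$ on $Z$, by $v(s)=ak+b\ord_E(s)$ for $s\in H^0(X,L^k)$. If $(s_i)$ is a basis of $H^0(X,L^k)$ adapted to the filtration given by $v$, then \cite{Li17a}
\begin{equation}\label{eq:vol}
A_Z(v)=a+bA_X(E),\qquad \operatorname{vol}(v)=\lim_{k\to\infty}\frac{n!}{k^n}\sum_i\Big(\frac{v(s_i)}k\Big)^{-n-1}.
\end{equation}
The next statement collects the deep results on which we rely.

\begin{theorem}[\cite{LX20,XZ25,LWX,HL,BLXZ,Li21}]\label{thm:stable}
\leavevmode
\begin{enumerate}
\item $\nvol$ is the infimum of $A_Z(v)^{n+1}\operatorname{vol}(v)$ over the valuations just described.
\item There is a $\T$-equivariant special test configuration $\mathcal X\to\mathbb C$ for $(X,-K_X)$ with the following property. Its central fibre $X_0$, a klt Fano variety, carries a bounded $\T$-invariant psh metric $\phi_\infty$ on $-K_{X_0}$ such that
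\[
(\ddb\phi_\infty/2\pi)^n=f_\infty^me^{-\phi_\infty},\qquad \int_{X_0}f_\infty e^{-\phi_\infty}=\int_{X_0}e^{-\phi_\infty}=\nvol,
\]
where $f_\infty$ lies between two positive constants.
\end{enumerate}
\end{theorem}

Part (1) says that $\mathbb C^*$-invariant divisorial valuations suffice \cite{LX20}. We indicate how (2) is assembled from the literature.

A minimising valuation exists \cite{Bl} and is quasi-monomial \cite{Xu}. It is unique up to scale \cite{XZ21}, hence $\T$-invariant. It degenerates $Z$ to a K-semistable Fano cone \cite{XZ25,LX18}, which in turn degenerates equivariantly to a K-polystable Fano cone $(Z_0,\xi)$ of normalised volume $\nvol$ \cite{LWX}. As in \cite{LWX}, the two steps combine into one equivariant special test configuration. Its quotient by the fibrewise $\mathbb C^*$ is $\mathcal X$.

Normalised to have log discrepancy $1$, the Reeb field $\xi$ is a positive affine function $\ell$ on the canonical moment polytope of $X_0$, with $\ell(0)=1$. K-polystability yields a weighted K\"ahler-Ricci soliton $\phi_\infty$ of weight $\ell^{-m}$, with bounded potential \cite{HL,BLXZ,Li21}; this weight was identified in \cite{AJL}. Then $f_\infty$ is the composition of $\ell$ with the moment map. The two integrals in (2) are those of $\ell^{-n-1}$ and $\ell^{-n-2}$ against the Duistermaat-Heckman measure. The first is the volume of $\xi$, and they agree because the Futaki invariant vanishes.

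\subsection{The upper bound}

The following is an analogue of the algebraic bound for the $H$-functional in \cite{He,DS}. It rests on the same convexity theorem.

\begin{proposition}\label{prop:upper}
For every $\phi$ we have $\cF(\phi)\le\nvol$.
\end{proposition}

\begin{proof}
Let $v$ be as in \eqref{eq:vol}. For large $k$, choose the adapted basis $(s_i)$ orthonormal for $\int|s|^2e^{-k\phi}dV$, and put
\[
\psi_t=\frac1k\log\sum_ie^{tv(s_i)}|s_i|^2,\qquad p_i=\frac{|s_i|^2}{\sum_j|s_j|^2},\qquad h=\dot\psi_0=\sum_ip_i\frac{v(s_i)}k.
\]
The function $t\mapsto-\log\int e^{-\psi_t}$ is convex by Berndtsson's theorem \cite{Be}.

Let $z$ be a local equation of $E$ at a general point, on a smooth model of $X$. On the region $|z|^2\le e^{-bt}$ we have $\psi_t\le at+O(1)$, and the pull-back of a volume form is comparable to $|z|^{2A_X(E)-2}$. Hence $\int e^{-\psi_t}\ge c\,e^{-tA_Z(v)}$ for large $t$. By convexity the derivative at $t=0$ is at most $A_Z(v)$, that is,
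\[
\int h\,e^{-\psi_0}\le A_Z(v)\int e^{-\psi_0}.
\]

The Bergman function $\sum|s_i|^2e^{-k\phi}$ equals $(1+o(1))k^n/n!$ uniformly as $k\to\infty$ \cite{Ze}. So $\psi_0\to\phi$ uniformly, and $\int h\,d\nu\le(A_Z(v)+o(1))\cV$. Jensen's inequality and \eqref{eq:vol} give
\[
\int h^{-n-1}dV\le\sum_i\Big(\frac{v(s_i)}k\Big)^{-n-1}\int p_i\,dV=\operatorname{vol}(v)+o(1).
\]
Finally, H\"older's inequality gives
\[
\cA^m\le\Big(\int h\,d\nu\Big)^{n+1}\int h^{-n-1}dV.
\]
Letting $k\to\infty$ we find $\cF\le A_Z(v)^{n+1}\operatorname{vol}(v)$, and we conclude by Theorem~\ref{thm:stable}(1).
\end{proof}

Together with Lemma~\ref{lem:deficit}, this proves $Y^\T(\omega)\le n\,\nvol{}^{1/(n+1)}$.

\section{Maximising sequences and the central fibre}\label{sec:degen}

Let $\mathcal X$ be the test configuration of Theorem~\ref{thm:stable}. Fix a $\T$-invariant Fubini-Study metric $\psi$ on $-K_{\mathcal X/\mathbb C}$. Let $\nu_t=e^{-\psi}|_{X_t}$ and $\beta_t=\ddb\psi|_{X_t}$. We need uniform estimates on the smooth fibres, which are all isomorphic to $X$.

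\begin{theorem}[\cite{DGG,GT}]\label{thm:family}
Fix $\Lambda>0$ and $1<\kappa<n/(n-1)$. There is a constant $C$ with the following property. Let $0<|t|<1/2$, and let $\phi$ be a smooth positively curved metric on $-K_{X_t}$ with $dV\le\Lambda\nu_t$. Then $\operatorname{osc}(\phi-\psi)\le C$, and for every function $u$ with $\int u\,dV=0$,
\begin{equation}\label{eq:sob}
\|u\|^2_{L^{2\kappa}(dV)}\le C\int|du|^2dV.
\end{equation}
\end{theorem}

The oscillation bound is due to Di Nezza, Guedj and Guenancia \cite{DGG}. The Sobolev inequality is the version in families, by Guedj and T\^o \cite{GT}, of the estimates of Guo, Phong, Song and Sturm \cite{GPSS}.

Both are stated for metrics whose density with respect to $\beta_t^n$ is bounded in $L^p(\beta_t^n)$, for some $p>1$. This holds here because $\nu_t/\beta_t^n$ satisfies such a bound, uniformly in $t$; see \cite[\S4]{DGG} and \cite{PT}. Indeed, this density is controlled by a negative power of an ideal that does not vanish identically on $X_0$, and $(\mathcal X,X_0)$ is plt by inversion of adjunction. The same bound shows that small neighbourhoods of $X_0^{\rm sing}$ have uniformly small $\nu_t$-measure.

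We fix once and for all an exponent $\kappa$ with $(n+1)/n<\kappa<n/(n-1)$.

\begin{proposition}\label{prop:initial}
There are nonzero $t_j\to0$ and smooth $\T$-invariant positively curved metrics $\phi_j$ on $-K_{X_{t_j}}$ such that
\[
|\phi_j-\psi|\le C,\qquad C^{-1}\le f_{\phi_j}\le C,\qquad \cF(\phi_j)\to\nvol.
\]
\end{proposition}

\begin{proof}
The function $\rho_\infty=f_\infty^me^{\psi-\phi_\infty}$ lies between two positive constants. Choose smooth $\T$-invariant functions $\rho_j$ on $\mathcal X$, with uniform positive upper and lower bounds, whose restrictions to $X_0$ converge to $\rho_\infty$ in $L^1(\nu_0)$.

Near each point of $X_0^{\rm reg}$ the family is a product. If $t_j\to0$ fast enough, then $\rho_j|_{X_{t_j}}\to\rho_\infty$ in $L^1_{\rm loc}$ in a countable family of product charts covering $X_0^{\rm reg}$. By Yau's theorem we can solve
\[
(\ddb\phi_j/2\pi)^n=c_j\rho_j\nu_{t_j},\qquad \sup(\phi_j-\psi)=0,
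\]
where the normalising constants $c_j$ tend to $1$. The solution is unique, hence $\T$-invariant. By Theorem~\ref{thm:family}, the functions $u_j=\phi_j-\psi$ are uniformly bounded. So $f_{\phi_j}^m=c_j\rho_je^{u_j}$ is bounded above and below.

After passing to a subsequence, $u_j$ converges in $L^1_{\rm loc}$ in the charts to a bounded $\beta_0$-psh function $u$ on $X_0^{\rm reg}$. It extends to $X_0$ by normality.

In a chart, write the equation as $\det(\phi_j)_{k\bar l}=F_j$, with $F_j\to F$ boundedly in $L^1_{\rm loc}$. For every positive Hermitian matrix $H$ of determinant $1$ we have $H^{k\bar l}(\phi_j)_{k\bar l}\ge nF_j^{1/n}$. This linear inequality passes to the limit. Mollifying, taking the infimum over $H$ and using the Bedford-Taylor convergence theorem, we obtain
\[
\big(\ddb(\psi+u)/2\pi\big)^n\ge\rho_\infty\nu_0.
\]
The two sides have the same total mass, so they are equal. By uniqueness \cite{EGZ}, $\psi+u-\phi_\infty$ is constant.

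Now
\[
\cA(\phi_j)=\int(c_j\rho_j)^{1/m}e^{-(n+1)u_j/m}d\nu_{t_j},\qquad \cV(\phi_j)=\int e^{-u_j}d\nu_{t_j}.
\]
The integrands are bounded, and no mass concentrates at $X_0^{\rm sing}$. So these converge to the corresponding integrals for $\psi+u$. As $\cF$ is unchanged by adding a constant to the metric, Theorem~\ref{thm:stable}(2) gives $\cF(\phi_j)\to\nvol$.
\end{proof}

\section{Regularity results}\label{sec:flow}

The metrics of Proposition~\ref{prop:initial} come with no control on the derivatives of $f$. To gain it, we run the flow
\begin{equation}\label{eq:flow}
\partial_t\phi=f_\phi
\end{equation}
for a fixed time. This parabolic Monge-Amp\`ere equation is a complex counterpart of the affine normal flow \cite{An}. The estimates below are modelled on Perelman's estimates for the K\"ahler-Ricci flow \cite{ST}.

\subsection{Evolution equations}

Let
\[
\sH=\partial_t-\frac fm\square,\qquad Q=|df|^2,\qquad |\nabla^2f|^2=|f_{ij}|^2+|f_{i\bar j}|^2,\qquad \langle du,dv\rangle=\re(u_iv_{\bar i}).
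\]

\begin{lemma}\label{lem:evol}
Along \eqref{eq:flow},
\begin{align}
\sH f&=f^2/m,\label{eq:Hf}\\
\sH Q&=-\frac fm|\nabla^2f|^2-\frac{Q^2}f+\frac{2Q\,\square f+3fQ}m,\label{eq:HQ}\\
\sH r&=|f_{ij}|^2+\frac{r^2+2\langle df,dr\rangle}m,\label{eq:Hr}\\
\frac d{dt}\log\cF&=(n+1)\,\cD/\cA.\label{eq:dF}
\end{align}
\end{lemma}

\begin{proof}
We have $\partial_tg_{i\bar j}=f_{i\bar j}$, so \eqref{eq:f} gives $m\,\partial_tf=f(\square f+f)$. This is \eqref{eq:Hf}. Next,
\begin{align*}
\partial_tQ&=-f_{i\bar j}f_jf_{\bar i}+\tfrac1m\big(2Q\,\square f+2f\langle d\square f,df\rangle+4fQ\big),\\
\square Q&=|\nabla^2f|^2+2\langle d\square f,df\rangle+R_{i\bar j}f_jf_{\bar i},
\end{align*}
and by \eqref{eq:f}, $\frac fmR_{i\bar j}f_jf_{\bar i}=\frac fmQ-f_{i\bar j}f_jf_{\bar i}+Q^2/f$. This gives \eqref{eq:HQ}. In the same way,
\begin{align*}
\sH\,\square f&=-|f_{i\bar j}|^2+\tfrac1m\big((\square f)^2+2\langle df,d\square f\rangle+2f\square f+2Q\big),\\
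m\,\sH(Q/f)&=-|\nabla^2f|^2-mQ^2/f^2+2Q\,\square f/f+2Q+2\langle df,d(Q/f)\rangle,
\end{align*}
and \eqref{eq:Hr} follows from \eqref{eq:r}.

Finally, $\frac d{dt}\cV=-\cA$. Since $\int f\square f\,d\nu=(n+1)\int Q\,d\nu$, we also have $\frac d{dt}\cA=\frac{n+1}m\int(Q-f^2)\,d\nu$. These two identities give \eqref{eq:dF}.
\end{proof}

\subsection{Uniform estimates}

\begin{proposition}\label{prop:smooth}
Suppose that $\Lambda^{-1}\le f\le\Lambda$ at time $0$, and let $T=m/2\Lambda$. The flow \eqref{eq:flow} has a smooth solution on $[0,T]$, along which $\Lambda^{-1}\le f\le2\Lambda$. There is $C$, depending only on $n$, $\Lambda$ and $c_1(X)^n$, such that
\[
|df|+|\square f|+|r|\le C\quad\text{on }[T/2,T],\qquad \int_{T/2}^T\int|dr|^2dV\,dt\le C.
\]
\end{proposition}

\begin{proof}
The equation is strictly parabolic, so it has a solution for short time. While the solution exists and $t\le T$, the bounds on $f$ follow from \eqref{eq:Hf} and the maximum principle.

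Using $|f_{i\bar j}|^2\ge(\square f)^2/n$ and $2Q\,\square f\le f(\square f)^2/n+nQ^2/f$ in \eqref{eq:HQ}, we get
\[
\sH Q\le-\frac{2Q^2}{mf}+\frac{3fQ}m.
\]
Hence $Q\le C/t$. Also, $Q$ is bounded up to $t=0$ in terms of the initial data.

To see that the solution exists up to time $T$, let $g_0$ be the initial metric, and let $C'$ denote constants that may depend on it. The Aubin-Yau inequality and \eqref{eq:f} give
\[
\sH\log\tr_{g_0}g\le\frac fm+\frac Qf+C'\tr_gg_0,\qquad \sH(\phi-\phi(0))\ge\frac fm\tr_gg_0-C'.
\]
Apply the maximum principle to $\log\tr_{g_0}g-K(\phi-\phi(0))$ with $K$ large. Since the volume forms are uniformly equivalent, so are $g$ and $g_0$. The operator $\det^{1/m}$ is concave, so the Evans-Krylov and Schauder estimates apply, and the solution extends to $[0,T]$.

By \eqref{eq:Hr}, $r\ge-m/t$. For the upper bound, let $\sH'=\sH-\frac2m\langle df,d\,\cdot\,\rangle$. On $[T/4,T]$ we have $Q\le C$, hence $|dQ|\le C|\nabla^2f|$ and $r^2\le C(|\nabla^2f|^2+1)$. So \eqref{eq:HQ} and \eqref{eq:Hr} yield
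\[
\sH'Q\le-c|\nabla^2f|^2+C,\qquad \sH'r\le C|\nabla^2f|^2+C.
\]
For $K$ large, $W=r+KQ$ then satisfies $\sH'W\le-cW^2+C$. Therefore $W\le C$ on $[T/2,T]$. This bounds $r$, and by \eqref{eq:r} it bounds $\square f$.

On $[T/2,T]$, \eqref{eq:bochner} now gives $\int|f_{ij}|^2dV\le C$. Multiplying \eqref{eq:Hr} by $r$ and integrating by parts, we find
\[
\frac d{dt}\int r^2dV\le-c\int|dr|^2dV+C.
\]
Integration in time gives the last estimate.
\end{proof}

\begin{corollary}[Theorem~\ref{thm:almost}]\label{cor:sequence}
There are $\T$-invariant metrics $\phi_j$ on $-K_X$ with $\cF(\phi_j)\to\nvol$ which satisfy the following, with constants independent of $j$:
\begin{enumerate}
\item[(a)] the Sobolev inequality \eqref{eq:sob} holds;
\item[(b)] $f+f^{-1}+|df|+|\square f|\le C$;
\item[(c)] $\|f_{ik}\|_{L^2}+\|r-\bar f\|_{L^2}\to0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Run the flow from each metric of Proposition~\ref{prop:initial}, on a common interval $[0,T]$. It preserves $\T$-invariance. As $f$ stays bounded, so does $\phi-\psi$. Thus $dV=f^me^{-\phi}\le C\nu_{t_j}$, and (a) holds at all times by Theorem~\ref{thm:family}. Property (b) holds on $[T/2,T]$ by Proposition~\ref{prop:smooth}.

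By \eqref{eq:dF} and Proposition~\ref{prop:upper}, $\cF$ stays between its initial value and $\nvol$. Consequently $\int_0^T\cD\,dt\to0$ as $j\to\infty$. We can therefore choose times in $[T/2,T]$ at which $\cD\to0$ and $\|dr\|_{L^2}\le C$. At these times (c) follows from \eqref{eq:interp}.
\end{proof}

Theorem~\ref{thm:almost} follows from this and Proposition~\ref{prop:upper}. Indeed, after scaling to unit volume, the Webster scalar curvature of $\theta_{\phi_j}$ is a fixed multiple of $r\cA^{1/(n+1)}$, and $\bar f\cA^{1/(n+1)}=\cF^{1/(n+1)}$.

\section{The Yamabe energy of almost Einstein structures}\label{sec:obata}

The aim of this Section is the following stable form of the Jerison-Lee theorem.

\begin{theorem}\label{thm:obata}
If a sequence $\phi_j$ satisfies (a), (b) and (c) of Corollary~\ref{cor:sequence}, then
\[
Y(\omega_j)\ge n\cF(\phi_j)^{1/(n+1)}-o(1).
\]
\end{theorem}

We drop the index $j$, and all constants are independent of it. Let $u>0$ realise $Y=Y(\omega)$, with $\|u\|_{L^q}=1$. Then
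\begin{equation}\label{eq:yamabe}
-2q\,\square u+Ru=Yu^{q-1}.
\end{equation}
By (b) and \eqref{eq:f}, $R$ is bounded, and so is $Y$.

\subsection{Estimates for the minimiser}

\begin{lemma}\label{lem:moser}
We have $C^{-1}\le u\le C$, $|du|\le C$, and $\|\nabla^2u\|_{L^2}+\|\nabla^2f\|_{L^2}\le C$.
\end{lemma}

\begin{proof}
The function $u^{q-2}$ has unit norm in $L^{n+1}$, and $n+1>\kappa/(\kappa-1)$. Moser iteration with \eqref{eq:sob} therefore gives $u\le C$. Hence $|\square u|\le Cu$.

The function $z=-\log u$ satisfies $\square z\ge|dz|^2-C$, so $\|dz\|_{L^2}\le C$. It is bounded below, and bounded above on a set of definite measure. Thus $\|z\|_{L^2}\le C$ by \eqref{eq:sob}, and Moser iteration gives $z\le C$.

For the gradient we argue as Tian and Zhang \cite{TZ}. With $U=|du|^2+1$,
\[
\square U=|\nabla^2u|^2+2\langle d\square u,du\rangle+|du|^2-m(\log f)_{i\bar k}u_ku_{\bar i}.
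\]
Multiply by $U^p$, for $p\ge0$, and integrate. In the second and last terms, integrate by parts once, so that only the bounded quantities $\square u$ and $d\log f$ remain. These two terms are then at most
\[
C\int U^{p+1/2}|\nabla^2u|+Cp\int U^p|dU|
\]
in absolute value. Therefore
\[
\int U^p|\nabla^2u|^2+p\int U^{p-1}|dU|^2\le C(p+1)\int U^{p+1}.
\]
Since $\int U\le C$ by \eqref{eq:yamabe}, Moser iteration bounds $U$. The case $p=0$ bounds $\nabla^2u$.

Finally, $\int|f_{i\bar k}|^2dV=\int(\square f)^2dV$, and $f_{ik}$ is controlled by (c).
\end{proof}

Write $u^{2/n}\eta=e^w\theta_\phi$, and let $dv=f^{-n-1}dV$. The form $e^w\theta_\phi$ has constant Webster scalar curvature $Y$, and \eqref{eq:conf} gives
\begin{equation}\label{eq:Yw}
\int e^{(n+1)w}dv=1,\qquad Y=\int e^{nw}\big(nr+n(n+1)|\partial w|^2\big)dv.
\end{equation}
Since $w$ is bounded, (c) shows that $Y>0$ for large $j$. We will prove that $w$ is almost constant.

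\subsection{The Jerison-Lee identity with error terms}

From now on, indices refer to a unitary frame for $\theta_\phi$ and to its Tanaka-Webster connection. The index $0$ denotes the derivative along the Reeb field of $\theta_\phi$.

On $U(1)$-invariant tensors, horizontal derivatives differ from those of $\omega$ by terms linear in $d\log f$. The Reeb field is $f$ times the fibrewise generator, plus a horizontal field linear in $df$. So the Reeb derivative of an invariant function is a contraction of its horizontal derivative with $df$.

We use two classes of tensors.
\begin{itemize}
\item $\mathfrak b$ stands for any tensor depending smoothly on $w$, $dw$, $f$, $df$ and bounded constants. By Lemma~\ref{lem:moser} it is bounded, and its horizontal derivative $\nabla\mathfrak b$ is bounded in $L^2$.
\item $\mathfrak s$ stands for the torsion of $\theta_\phi$, its conjugate, or $r-\bar f$. By (c) it tends to zero in $L^2$.
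\end{itemize}
We write $\simeq$ for equality modulo contractions $\mathfrak s*\mathfrak b$. We write $\equiv$ for equality modulo
\[
\mathfrak s*\mathfrak b,\qquad \mathfrak s*\mathfrak b*\nabla\mathfrak b,\qquad \nabla\mathfrak s*\mathfrak b.
\]
The integral of a scalar error term tends to zero: use Cauchy-Schwarz for the first two types, and integrate by parts for the third.

Set $a=\bar f/(n+1)$ and $b=Y/n(n+1)$. Define the following functions, all of class $\mathfrak b$:
\[
\tau=w_0,\qquad s=|\partial w|^2+be^w+a,\qquad k=s-i\tau.
\]
We have $w_{\alpha\bb}-w_{\bb\alpha}=i\tau\delta_{\alpha\beta}$. Together with the trace of \eqref{eq:conf}, this gives
\begin{equation}\label{eq:trace}
w_{\alpha\ba}=-\frac n2(k-2a)+\frac{n(r-\bar f)}{2(n+1)}.
\end{equation}
Since $R_{\alpha\bb}=r\delta_{\alpha\beta}$, the commutation relations of \cite[Lemma 2.3]{Lee} give
\begin{equation}\label{eq:comm}
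\begin{gathered}
w_{\alpha0}\simeq\tau_\alpha,\qquad w_{\alpha\beta\ba}\simeq w_{\alpha\ba\beta}+i\tau_\beta+(n+1)a\,w_\beta,\\
w_{\alpha\bb\ba}\simeq w_{\alpha\ba\bb},\qquad \tau_{\alpha\ba}\equiv(w_{\alpha\ba})_0.
\end{gathered}
\end{equation}
Following Jerison and Lee \cite{JL}, in the arrangement of Ma and Ou \cite{MO}, put
\begin{gather*}
D_{\alpha\beta}=w_{\alpha\beta}-w_\alpha w_\beta,\qquad E_{\alpha\bb}=w_{\alpha\bb}-\tfrac1nw_{\gamma\bar\gamma}\delta_{\alpha\beta},\\
D_\alpha=D_{\alpha\beta}w_\bb,\qquad E_\alpha=E_{\alpha\bb}w_\beta,\qquad G_\alpha=i\tau_\alpha+\tfrac12kw_\alpha.
\end{gather*}
The tensor $E_{\alpha\bb}$ is Hermitian and trace-free.

\begin{lemma}\label{lem:JL}
Let $V_\alpha=e^{(n-1)w}\big[(s+2i\tau)E_\alpha+(s-2i\tau)D_\alpha-3i\tau G_\alpha\big]$. Then
\[
\re V_{\alpha,\ba}\equiv e^{(n-1)w}\Big[s\big(|D_{\alpha\beta}|^2+|E_{\alpha\bb}|^2\big)+|D_\alpha+E_\alpha|^2+2\re\big((D_\alpha-E_\alpha)\overline{G_\alpha}\big)+3|G_\alpha|^2\Big].
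\]
\end{lemma}

\begin{proof}
Let $\mathsf d=D_\alpha w_\ba$, $\mathsf e=E_\alpha w_\ba$ and $\mathsf g=G_\alpha w_\ba$. Note that $\mathsf e$ is real. Differentiating $s$ and using \eqref{eq:trace}, we get
\begin{equation}\label{eq:first}
s_\alpha\simeq D_\alpha+E_\alpha+\tfrac12kw_\alpha,\qquad i\tau_\alpha=G_\alpha-\tfrac12kw_\alpha.
\end{equation}
Hence
\begin{equation}\label{eq:kbar}
\bar k_\alpha\simeq D_\alpha+E_\alpha+G_\alpha,\qquad k_\alpha\simeq D_\alpha+E_\alpha-G_\alpha+kw_\alpha.
\end{equation}

We now compute three divergences. By \eqref{eq:trace}, \eqref{eq:comm} and \eqref{eq:kbar},
\begin{align*}
D_{\alpha\beta,\ba}&\equiv-\tfrac n2k_\beta+i\tau_\beta+(n+1)aw_\beta+\tfrac{n+1}2(k-2a)w_\beta-E_\beta\\
&\equiv-\tfrac n2D_\beta+\tfrac{n+2}2(G_\beta-E_\beta),\\
E_{\alpha\bb,\ba}&\equiv\tfrac{1-n}2k_\bb.
\end{align*}
It follows that
\begin{align}
E_{\alpha,\ba}&\equiv|E_{\alpha\bb}|^2+\tfrac{1-n}2(\bar{\mathsf d}+\mathsf e+\bar{\mathsf g}),\label{eq:divE}\\
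D_{\alpha,\ba}&\equiv|D_{\alpha\beta}|^2+\tfrac{2-n}2\mathsf d+\tfrac{n+2}2(\mathsf g-\mathsf e).\label{eq:divD}
\end{align}
Next, $G_{\alpha,\ba}=i\tau_{\alpha\ba}+\frac12k_\ba w_\alpha+\frac12kw_{\alpha\ba}$. We have $\re\tau_{\alpha\ba}\equiv-\frac n2s_0$, and
\[
s_0\simeq2\re(\tau_\alpha w_\ba)+be^w\tau=2\im\mathsf g+(s-a)\tau,\qquad \im\big(\tfrac12kw_{\alpha\ba}\big)\simeq\tfrac n2(s-a)\tau.
\]
Therefore
\begin{equation}\label{eq:divG}
\im G_{\alpha,\ba}\equiv-\big(n+\tfrac12\big)\im\mathsf g-\tfrac12\im\mathsf d.
\end{equation}

Finally, by \eqref{eq:first}, the derivatives of the coefficients in $V_\alpha$ are
\begin{align*}
(s+2i\tau)_\ba&\simeq\overline{D_\alpha+E_\alpha-2G_\alpha}+\tfrac32\bar kw_\ba,\\
(s-2i\tau)_\ba&\simeq\overline{D_\alpha+E_\alpha+2G_\alpha}-\tfrac12\bar kw_\ba,\\
(-3i\tau)_\ba&=3\overline{G_\alpha}-\tfrac32\bar kw_\ba.
\end{align*}
Expand $e^{-(n-1)w}\re V_{\alpha,\ba}$. The error terms in the last display multiply tensors of the form $\mathfrak b+\mathfrak b*\nabla\mathfrak b$. Those in \eqref{eq:divE}--\eqref{eq:divG} multiply functions of class $\mathfrak b$. So all errors are of the allowed types.

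The terms quadratic in $D$, $E$, $G$ are those in the statement. The linear terms are listed below according to their origin.
\[
\begin{array}{c|ccccc}
&e^{(n-1)w}&\text{coefficients}&\eqref{eq:divE}&\eqref{eq:divD}&\eqref{eq:divG}\\\hline
s\,\mathsf e&n-1&3/2&(1-n)/2&-(n+2)/2&0\\
s\re\mathsf d&n-1&-1/2&(1-n)/2&(2-n)/2&0\\
s\re\mathsf g&0&-3/2&(1-n)/2&(n+2)/2&0\\
\tau\im\mathsf d&2(n-1)&1/2&1-n&2-n&-3/2\\
\tau\im\mathsf g&3(n-1)&3/2&1-n&n+2&-3n-3/2
\end{array}
\]
Each row sums to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obata}]
We have $|\partial w|^2\big(|D_{\alpha\beta}|^2+|E_{\alpha\bb}|^2\big)\ge|D_\alpha|^2+|E_\alpha|^2$, and $b>0$ for large $j$. So the bracket in Lemma~\ref{lem:JL} is at least
\[
a\big(|D_{\alpha\beta}|^2+|E_{\alpha\bb}|^2\big)+|D_\alpha+E_\alpha|^2+|D_\alpha+G_\alpha|^2+|E_\alpha-G_\alpha|^2+|G_\alpha|^2.
\]
The integral of $V_{\alpha,\ba}$ against $dv$ vanishes. Hence $D_\alpha+E_\alpha$ and $G_\alpha$ tend to zero in $L^2$. By \eqref{eq:kbar}, so does $\bar k_\alpha$.

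Now $k$ is a function on the compact K\"ahler manifold $X$, so $\|\partial k\|_{L^2(dV)}=\|\bar\partial k\|_{L^2(dV)}$. By \eqref{eq:sob}, $k$ is within $o(1)$ of a constant in $L^2$. By \eqref{eq:trace}, the same is true of $w_{\alpha\ba}$. This function has $dv$-mean zero, so it tends to zero in $L^2$. Therefore
\[
\int|\partial w|^2dv=-\re\int w\,w_{\alpha\ba}\,dv\to0.
\]
By \eqref{eq:sob} again, $w$ is within $o(1)$ of a bounded constant $w_*$ in $L^2$.

The first relation in \eqref{eq:Yw} gives $e^{(n+1)w_*}\cA=1+o(1)$. The second, together with (c), gives
\[
Y\ge n\bar fe^{nw_*}\cA-o(1)=n\bar f\cA^{1/(n+1)}-o(1)=n\cF^{1/(n+1)}-o(1).\qedhere
\]
\end{proof}

\subsection{The CR Yamabe invariant and K-stability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:deficit} and Proposition~\ref{prop:upper}, every $\T$-invariant $\omega$ satisfies
\begin{equation}\label{eq:chain}
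Y(\omega)\le Y^\T(\omega)\le n\cF^{1/(n+1)}-n\cD\cA^{-n/(n+1)}\le n\,\nvol{}^{1/(n+1)}.
\end{equation}
By Theorem~\ref{thm:obata}, the left-hand side tends to the right-hand side along the $\T$-invariant sequence of Corollary~\ref{cor:sequence}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A Reeb field $\chi$ defines a valuation $\mathrm{wt}_\chi$ on $Z$. By \cite{MSY}, the value of $\mathrm{EH}$ on a Sasaki form with Reeb field $\chi$ is
\begin{equation}\label{eq:MSY}
4\pi n\Big(A_Z(\mathrm{wt}_\chi)^{n+1}\operatorname{vol}(\mathrm{wt}_\chi)/n!\Big)^{1/(n+1)}.
\end{equation}
So by Theorem~\ref{thm:main}, $\Ysup=\mathcal{EH}_{\min}$ if and only if $\mathrm{wt}_{\chi_{\min}}$ computes $\nvol$. By \cite{LX18}, this is equivalent to the K-semistability of $(Z,\chi_{\min})$. This proves (1).

If $\omega$ is a maximiser, then $\cD=0$ by \eqref{eq:chain}. By \eqref{eq:interp}, $f_{ij}=0$ and $r=\bar f>0$. Thus $\theta_\phi$ has no torsion and positive constant Webster Ricci curvature, so a multiple of it is Sasaki-Einstein.

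Conversely, a Sasaki-Einstein form in $[\eta_\omega]^\T$ is a constant multiple of $\theta_\phi$ \cite{AJL}. Then $f_{ij}=0$, $r=\bar f$ and $\cD=0$. Theorem~\ref{thm:obata}, applied to a constant sequence, shows that the first two inequalities in \eqref{eq:chain} are equalities. Hence $\mathcal Y^\T_{CR}(\omega)=\mathrm{EH}(\theta_\phi)$. By \eqref{eq:MSY} and Theorem~\ref{thm:main}, this is at least $\Ysup(X,L)$.
\end{proof}

\end{document}
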